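\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\gro}[3]{\langle #1,#2\rangle_{#3}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\MCG}{\operatorname{MCG}}
\newcommand{\cR}{\mathcal R}

\title{Power subgroups of hyperbolic groups are free}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every large odd $n$, the $n$-th powers of all the elements of a torsion-free hyperbolic group generate a free group, and that a basis can be chosen among these powers. Every hyperbolic group is an extension of a free group by a group of finite exponent. More generally, the kernels of the partial periodic quotients of a group acting acylindrically on a hyperbolic space are free when the exponent is large. For mapping class groups this answers a question of Coulon.
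\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Given a group $G$ and an integer $n$, let $G^n$ be the subgroup generated by the $n$-th powers of all the elements of $G$. The Burnside problem asks when $G/G^n$ is finite. Novikov and Adian showed that this quotient is infinite if $G$ is a non-abelian free group and $n$ is large and odd \cite{NA}. Ol'shanskii extended their theorem to non-elementary torsion-free hyperbolic groups \cite{Ols}. Ivanov and Ol'shanskii removed the assumption on torsion, for suitable exponents \cite{IO}. Delzant and Gromov recast the construction in geometric terms \cite{DG}, and Coulon carried it over to groups acting acylindrically on a hyperbolic space \cite{Cou16,Cou18}.

These results describe the quotient. Our subject is the kernel. For a single relation its structure is classical. As stated by Gromov \cite{Gro} and proved by Delzant \cite{Del}, the normal closure of a suitable power of a loxodromic element in a hyperbolic group is free. Dahmani, Guirardel and Osin generalized this to acylindrical actions and found a basis made of conjugates of the relation \cite{DGO}, in the spirit of the theorem of Cohen and Lyndon \cite{CL}; see also \cite{Sun,CMM}.

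Those proofs need the relations to overlap very little, which fails for the set of all $n$-th powers. Even after redundant relations have been discarded, a relation may run along half of a shorter one, and this happens at infinitely many scales. Nor is it enough that the non-trivial elements of $G^n$ have large translation length. That property forces freeness under a bound on the number of generators \cite{Arz,KW}, but not in general, as finite covers of a closed surface show. We prove that the conclusion of the one-relation theorem nevertheless holds for all the relations at once.

\subsection*{Hyperbolic groups}

\begin{theo}\label{intro:tf}
Let $G$ be a torsion-free hyperbolic group. There is an integer $n_0$ such that for every odd $n\geq n_0$ the group $G^n$ is free, and has a basis consisting of $n$-th powers.
\end{theo}

Using Coulon's treatment of even exponents, we can allow arbitrary torsion.

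\begin{theo}\label{intro:hyp}
Let $G$ be a non-elementary hyperbolic group. There are positive integers $p$ and $n_0$ such that for every multiple $n\geq n_0$ of $p$ the group $G^n$ is free, and has a basis consisting of $n$-th powers. In particular, every hyperbolic group has a free normal subgroup whose quotient has finite exponent.
\end{theo}

This applies, for instance, to hyperbolic groups with property (T) and to those of arbitrarily large cohomological dimension.

\begin{coro}\label{intro:coro}
Let $G$ and $n$ be as in Theorem \ref{intro:tf} or Theorem \ref{intro:hyp}.
\begin{enumerate}
\item For every subset $S$ of $G$, the subgroup $\langle s^n : s\in S\rangle$ is free.
\item Every subgroup of $G$ that is not virtually free has infinite image in $G/G^n$.
\item If $G$ is the fundamental group of a closed negatively curved manifold, then this manifold has a regular cover that is homotopy equivalent to a graph and whose deck group has exponent dividing $n$.
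\end{enumerate}
\end{coro}

The exponent in (1) depends neither on $S$ nor on its cardinality.

\subsection*{Mapping class groups}

Let $\Sigma$ be a compact orientable surface of genus $g$ with $b$ boundary components, where $3g+b-3>1$. Ivanov asked for normal subgroups of $\MCG(\Sigma)$ that are \emph{purely pseudo-Anosov}, meaning that all their non-trivial elements are pseudo-Anosov \cite[Problem 3]{Iva}. The first examples, in \cite{DGO}, are free. Coulon observed that the $n$-th powers of all pseudo-Anosov elements never generate such a subgroup. He then built a purely pseudo-Anosov normal subgroup containing a fixed power of most of them, and asked whether it is free \cite[Section 1]{Cou16}. We show that it is, once the parameters of his construction are large enough.

\begin{theo}\label{intro:mcg}
There are integers $\kappa$ and $n_0$ such that for every odd $n\geq n_0$ the group $\MCG(\Sigma)$ has a normal subgroup $K$ with the following properties.
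\begin{enumerate}
\item $K$ is free, with a basis of $n$-th powers.
\item $K$ is purely pseudo-Anosov, and is not finitely generated as a normal subgroup.
\item For every pseudo-Anosov $f$, either $f^{\kappa n}\in K$, or $f^\kappa u\in K$ for some periodic or reducible $u$.
\end{enumerate}
\end{theo}

\subsection*{Acylindrical actions}

An action on a metric space $X$ is \emph{acylindrical} if, for every $l$, the number of elements moving two sufficiently distant points by at most $l$ is uniformly bounded. For a group $N$ acting acylindrically on a hyperbolic space $X$, let $e(N,X)$ be the least common multiple of the exponents of the groups $F\rtimes\operatorname{Aut}(F)$. Here $F$ runs over the maximal finite normal subgroups of the maximal loxodromic subgroups of $N$. This number is $1$ if $N$ is torsion-free.

\begin{theo}\label{intro:acyl}
Let $G$ be a group with a non-elementary acylindrical action on a hyperbolic length space $X$. Let $N$ be a normal subgroup without involution such that $e(N,X)$ is odd. For every sufficiently large odd multiple $n$ of $e(N,X)$ there is a normal subgroup $K$ of $G$, contained in $N$, such that
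\begin{enumerate}
\item $K$ is free, with a basis consisting of $n$-th powers;
\item every elliptic subgroup of $G$ embeds in $G/K$;
\item every element of $N/K$ either has order dividing $n$ or is the image of an elliptic element;
\item infinitely many elements of $N/K$ are not images of elliptic elements, and $K$ is not finitely generated as a normal subgroup.
\end{enumerate}
\end{theo}

In the last two theorems $K$ is Coulon's subgroup, and only the first assertion is new. We obtain no explicit value for $n_0$, and our exponents are larger than those for which the quotient is known to be infinite.

\medskip

All these statements follow from Theorem \ref{main}, which says that the kernel of any iterated geometric small cancellation quotient is free. Such a quotient is the limit of a sequence $G_0\to G_1\to\cdots$, where $G_i$ acts on a hyperbolic space $X_i$. Freeness at each step does not suffice, since free groups are closed under neither extensions nor increasing unions.

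We start from the windmills of Dahmani, Guirardel and Osin \cite[Section 5]{DGO}, which absorb the relations of one small cancellation step a few at a time. We grow a windmill in every space $X_i$ simultaneously. Each new generator comes with a point, its tip, which certifies by ping-pong that it is free from the previous ones. The main step is to move such a certificate from $X_{i+1}$ to $X_i$. To do so we first enlarge the windmill of $X_i$ until only a gap around the tip remains. Distinct translates of this gap are far apart, so it can be closed freely. The relations that run along the gap are absorbed afterwards.

\subsection*{Outline of the paper}
Section \ref{sec:hyp} fixes conventions on hyperbolic spaces and sets up the ping-pong argument. In Section \ref{sec:sc} we recall the small cancellation theorem and deduce the four properties of a small cancellation step that we use. Section \ref{sec:wind} develops windmills and proves Theorem \ref{main}. The results stated above are derived in Section \ref{sec:app}.

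\section{Hyperbolic geometry}\label{sec:hyp}

\subsection{Definitions}

The Gromov product is $\gro xyz=\frac12\left(d(x,z)+d(y,z)-d(x,y)\right)$. A space is \emph{$\delta$-hyperbolic} if
\[
\gro xzt\geq\min\{\gro xyt,\gro yzt\}-\delta
\]
for all $x,y,z,t$. A subset $Y$ is \emph{$\alpha$-quasi-convex} if $d(x,Y)\leq\gro y{y'}x+\alpha$ for all $x$ and all $y,y'\in Y$. We write $Y^{+a}$ for the closed $a$-neighborhood of $Y$.

In this section $X$ is a $1$-hyperbolic length space. A \emph{segment} $[x,y]$ is any path from $x$ to $y$ of length at most $d(x,y)+1$. The \emph{hull} of a subset $V$ is the union of all segments with both endpoints in $V$.

The symbol $O(1)$ stands for a quantity bounded by a universal constant. \emph{Close} means at distance $O(1)$, and \emph{large} means larger than a universal constant. We freely use the fact that a bounded number of points and segments can be approximated by a tree up to $O(1)$; see \cite{CDP}. The conditions that we propagate through inductions involve only fixed constants, so these errors never accumulate.

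\subsection{Quasi-convex subsets and axes}

\begin{lemm}\label{hull}
There is a universal constant $\alpha$ such that, for every $V\subset X$, the union of $\hull V$ and of any family of segments with an endpoint in $V$ is $\alpha$-quasi-convex.
\end{lemm}

\begin{proof}
Any two points of this set are joined inside it by three consecutive segments, and quadrilaterals are thin.
\end{proof}

The next lemma is the usual local-to-global principle \cite[Chapitre 3]{CDP}.

\begin{lemm}\label{broken}
Let $x_0,\dots,x_k$ be points with $\gro{x_{s-1}}{x_{s+1}}{x_s}=O(1)$ for $0<s<k$. Assume that $d(x_s,x_{s+1})$ is large for $0<s<k-1$. Then $[x_0,x_1]\cup\dots\cup[x_{k-1},x_k]$ is at Hausdorff distance $O(1)$ from $[x_0,x_k]$, and the latter passes close to $x_1,\dots,x_{k-1}$ in this order. The bounds do not depend on $k$.
\end{lemm}

A \emph{projection} of $x$ on $Y$ is a point $p\in Y$ with $d(x,p)\leq d(x,Y)+1$. If $Y$ is $O(1)$-quasi-convex, then $\gro xyp=O(1)$ for every $y\in Y$.

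Let $W$ and $W'$ be $\alpha$-quasi-convex subsets at a large distance from each other. A \emph{bridge} between them is a segment $[e,e']$ with $e\in W$, $e'\in W'$ and $d(e,e')\leq d(W,W')+1$. Its endpoints are its \emph{feet}. We have
\begin{equation}\label{foot}
\gro wze=O(1)\qquad\text{for all } w\in W,\ z\in[e,e'],
\end{equation}
and similarly at $e'$. By Lemma \ref{broken}, the bridge is close to a subsegment of every segment from $W$ to $W'$.

The translation length $\|g\|=\inf_x d(x,gx)$ of an isometry differs from its stable translation length by $O(1)$. If $\|g\|$ is large, then $g$ is loxodromic and has an \emph{axis}. This is a $g$-invariant bi-infinite path whose part between any two points $x,y$ is at Hausdorff distance $O(1)$ from $[x,y]$. If $g=h^n$, then $h$ shifts this axis along itself by $\|h\|$, up to $O(1)$. See \cite[Sections 3.1 and 3.2]{Cou16}.

\subsection{Handles}

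Let $L$ be a group acting on $X$ by isometries, and fix $o\in X$. A \emph{pair} $(H,V)$ consists of a subgroup $H\leq L$ and an $H$-invariant subset $V\subset X$ containing $o$. Let $D$ be a universal constant, chosen large compared with all the terms $O(1)$ in this paper. None of those terms depends on $D$.

\begin{defi}
Let $(g_j)_{j\in J}$ be elements of $L$. For each $j$, let $p_j$ be a point on a segment $[o,g_jo]$, and put $q_j=g_j^{-1}p_j$. The \emph{tips} are the points $hp_j$ and $hq_j$, for $h\in H$ and $j\in J$. Tips with different labels are regarded as different. Let $U$ be the disjoint union of $V$ and the set of tips. We call $(g_j,p_j)_{j \in J}$ a \emph{system of handles} for $(H,V)$ if
\[
\gro u{u'}t\geq D\qquad\text{for every tip $t$ and all } u,u'\in U\setminus\{t\}.
\]
\emph{Attaching} the handles produces the pair $(H',V')$, where $H'=\langle H,g_j : j\in J\rangle$ and $V'=H'V$.
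\end{defi}

Taking $u=u'$ shows that a tip is at distance at least $D$ from every other element of $U$.

\begin{prop}\label{pingpong}
In this situation the following hold.
\begin{enumerate}
\item The $g_j$ freely generate a free group $F$, and $H'=H*F$.
\item Let $x,y\in V'$. There is a sequence $x=t_0,t_1,\dots,t_{k+1}=y$ in which any two consecutive points lie in a common $H'$-translate of $U$, and $[x,y]$ passes close to $t_1,\dots,t_k$ in this order. For $1\leq s\leq k$, the point $t_s$ is a translate $wp_j$ with $w\in H'$, and within distance $D/2$ of $t_s$ the segment $[x,y]$ is close to $w[o,g_jo]$.
\item The segment $[q_j,p_j]$ is close to an axis of $g_j$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $w=h_0g_{j_1}^{\epsilon_1}h_1\cdots g_{j_k}^{\epsilon_k}h_k$ be a reduced word of the abstract free product, with $\epsilon_s=\pm1$. Let $w_s$ be its prefix ending with $h_s$. Take $t_0=x\in V$ and $t_{k+1}=y\in wV$. Put $t_s=w_{s-1}p_{j_s}$ if $\epsilon_s=1$, and $t_s=w_{s-1}q_{j_s}$ otherwise.

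Then $t_s$ is a tip of both $w_{s-1}U$ and $w_sU$. Since the word is reduced, $t_s$ and $t_{s+1}$ are different elements of $w_sU$. The point $t_s$ lies on a segment from $b=w_{s-1}o\in w_{s-1}V$ to $b'=w_sh_s^{-1}o\in w_sV$. We have
\[
\gro{t_{s-1}}b{t_s}\geq D,\qquad \gro{t_{s+1}}{b'}{t_s}\geq D,\qquad \gro b{b'}{t_s}\leq1,
\]
hence $\gro{t_{s-1}}{t_{s+1}}{t_s}=O(1)$. Lemma \ref{broken} gives (2). If $k\geq1$ it also gives $d(x,wx)\geq D-O(1)>0$, which proves (1). For (3), apply (2) to high powers of $g_j$.
\end{proof}

\section{Small cancellation theory}\label{sec:sc}

\subsection{The small cancellation theorem}

Let $G$ act by isometries on a $\delta$-hyperbolic length space $X$, with $\delta\leq1$. A loxodromic isometry has a \emph{cylinder} $Y$, which depends only on its two fixed points at infinity \cite[Section 3.2]{Cou16}. The cylinder is $2\delta$-quasi-convex and at Hausdorff distance $O(1)$ from an axis. Its length metric satisfies $d\leq d_Y\leq d+8\delta$.

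A \emph{family of relations} is a conjugation-invariant set $\cR$ of cyclic subgroups of $G$ generated by loxodromic elements. For $R\in\cR$, let $Y_R$ be the cylinder of a generator and $\ell_R$ its stable translation length. Put
\[
\Delta(\cR)=\sup_{R\neq R'}\diam\left(Y_R^{+5\delta}\cap Y_{R'}^{+5\delta}\right),\qquad T(\cR)=\inf_R\ell_R .
\]

The \emph{cone-off} $\dot X$ of radius $\rho$ is obtained by attaching to $X$ a cone over each $Y_R$, with apex $v_R$. The points of this cone are the pairs $(y,t)\in Y_R\times[0,\rho]$, where $t$ is the distance to the apex. Its metric is given by
\begin{equation}\label{cone}
\cosh d\big((y,t),(y',t')\big)=\cosh t\cosh t'-\sinh t\sinh t'\cos\min\Big\{\pi,\frac{d_{Y_R}(y,y')}{\sinh\rho}\Big\}.
\end{equation}
In particular this distance is at most $t+t'$, with equality if $d_{Y_R}(y,y')\geq\pi\sinh\rho$. Let $M$ be the subgroup generated by the relations, and put $\bar G=G/M$ and $\bar X=\dot X/M$.

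The next theorem goes back to \cite{DG}. We use the version of \cite[Proposition 6.7, Lemmas 5.7 and 5.8, Corollary 3.12, Proposition 3.15]{Cou14}, which is recalled in \cite[Sections 4 and 5]{Cou16}.

\begin{theo}\label{sc}
There are constants $\delta_0,\Delta_0\in(0,1]$, $\bar\delta\geq1$ and $\rho_0$ with the following property. Assume that $\rho\geq\rho_0$, $\delta\leq\delta_0$, $\Delta(\cR)\leq\Delta_0$ and $T(\cR)\geq8\pi\sinh\rho$. Then:
\begin{enumerate}
\item $\dot X$ and $\bar X$ are $\bar\delta$-hyperbolic length spaces.
\item The map $X\to\dot X$ is $1$-Lipschitz. Two points of $X$ at distance $t<2\rho$ in $\dot X$ are at distance at most $\pi\sinh(t/2)$ in $X$.
\item If $d_{\dot X}(z,z')<d_{\dot X}(z,X)$, then $z$ and $z'$ lie in the same cone and their distance is given by \eqref{cone}. Distinct apices are at least $2\rho$ apart.
\item The stabilizer of $v_R$ in $M$ is $R$.
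\item If $z$ is at distance at least $\rho/10$ from every apex, then $\dot X\to\bar X$ is isometric on $B(z,\rho/20)$. Non-trivial elements of $M$ move the points of $X$ by at least $\rho/5$ in $\dot X$.
\end{enumerate}
\end{theo}

We fix such constants, with $\rho$ so large compared with $\bar\delta$ that stability of local quasi-geodesics applies in the following form \cite[Corollary 2.6]{Cou14}. In a $\bar\delta$-hyperbolic space, a $(\rho/100)$-local $(1,10\bar\delta)$-quasi-geodesic is a global $(2,10\bar\delta)$-quasi-geodesic. It is at Hausdorff distance at most $25\bar\delta$ from any $(1,\bar\delta)$-quasi-geodesic with the same endpoints, and the Gromov product of its endpoints at any of its points is at most $10\bar\delta$. From now on the hypotheses of Theorem \ref{sc} are assumed.

\subsection{Angles}

For $R\in\cR$ and $V\subset X$, let $\pi_R(V)$ be the set of projections of points of $V$ on $Y_R$. Define the \emph{angles}
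\[
\angle_R(V)=\diam\pi_R(V),\qquad\angle_R(x,y)=\angle_R(\{x,y\}).
\]
We allow $x$ or $y$ to be a relation $R'\neq R$, which then stands for the set $Y_{R'}$. Angles are equivariant and satisfy the triangle inequality.

If $x,y\in X$ and $\angle_R(x,y)$ is large, then $[x,y]$ contains a subsegment close to $Y_R$ whose endpoints are close to $\pi_R(x)$ and $\pi_R(y)$. We call it the \emph{passage along $R$}. Its length is $\angle_R(x,y)+O(1)$. If the angle is not large, the passage is declared empty.

The following facts come from tree approximation and the bound on $\Delta(\cR)$.

\begin{lemm}\label{angles}
Let $R\in\cR$ and $x,y\in X$.
\begin{enumerate}
\item We have $\angle_R(x,y)\leq d(x,y)+O(1)$, and $\angle_R(Y_{R'})=O(1)$ for $R'\neq R$. Passages along distinct relations overlap by $O(1)$.
\item For $u,u'\in[x,y]$, the angle $\angle_R(u,u')$ is, up to $O(1)$, the length of the part of the passage lying between $u$ and $u'$.
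\item Let $V^*$ be the union of $\hull V$ and of all the cylinders $Y_{R'}$, $R'\neq R$, for which $\angle_{R'}(V)$ is large. Then $\pi_R(V^*)$ is close to the hull of $\pi_R(V)$. Hence $\angle_R(V^*)\leq\angle_R(V)+O(1)$.
\item There is $k\in R$ with $d(x,ky)\leq d(x,y)-\angle_R(x,y)+\ell_R/2+O(1)$. Hence, if $d(x,y)\leq d(x,My)+1$, then $\angle_R(x,y)\leq\ell_R/2+O(1)$.
\end{enumerate}
\end{lemm}

For (3), note that each such $Y_{R'}$ comes close to $\hull V$, and apply (1). For (4), choose $k$ with $\angle_R(x,ky)\leq\ell_R/2+O(1)$.

\subsection{Reduced pairs}

For $z\in\dot X$, let $b(z)\in X$ be its radial projection: $b(z)=z$ on $X$, $b(y,t)=y$ for $t>0$, and $b(v_R)$ is any point of $Y_R$. For $z,z'\neq v_R$ we put $\angle_R(z,z')=\angle_R(b(z),b(z'))$.

The next lemma adapts to the cone-off two familiar facts on electrified spaces; compare \cite{Far,KR}.

\begin{lemm}\label{elec}
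There is a constant $B$, depending only on $\rho$, such that the following hold for every $(1,\bar\delta)$-quasi-geodesic $\sigma$ of $\dot X$, with endpoints $z$ and $z'$.
\begin{enumerate}
\item If $z,z'\in X$, then $\sigma$ is at Hausdorff distance at most $B$, in $\dot X$, from every segment $[z,z']$ of $X$.
\item If $\sigma$ avoids $B(v_R,1)$, then $\angle_R(z,z')\leq B$.
\end{enumerate}
\end{lemm}

\begin{proof}
Theorem \ref{sc}(2) and (3) give the following alternative.

\smallskip
$(*)$ If $d_{\dot X}(w,w')\leq1/4$, then either $d_X(b(w),b(w'))=O(1)$, or $w$ and $w'$ lie in one cone and their distance is given by \eqref{cone}.
\smallskip

(1) Let $\gamma=[z,z']$, and let $f(w)$ be a projection of $b(w)$ on $\gamma$. The projection of a cylinder on $\gamma$ either has diameter $O(1)$, or spans a subsegment close to that cylinder. By $(*)$, if $d_{\dot X}(w,w')\leq1/4$, then the part of $\gamma$ between $f(w)$ and $f(w')$ has diameter at most $C=2\rho+O(1)$ in $\dot X$. Thus the part of $\gamma$ between two of its points $u,u'$ is covered by at most $4d_{\dot X}(u,u')+2$ subsegments of $\dot X$-diameter at most $C$.

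Cut $\gamma$ at points $u_0,\dots,u_k$ into as few such subsegments as possible. By minimality,
\[
(|s-t|-2)/4\leq d_{\dot X}(u_s,u_t)\leq C|s-t| .
\]
So $(u_s)$ is a quasi-geodesic of $\dot X$ with constants depending only on $\rho$. Stability of quasi-geodesics gives (1), with some constant $B_1$.

(2) By $(*)$ and \eqref{cone}, two points of $\sigma$ at distance at most $1/4$ make an angle at most $\pi\sinh\rho+O(1)$ at $R$. Let $B_2$ be much larger than $B_1+\rho$. The part of $\sigma$ between its first and last visits to $B(v_R,B_2)$ has length at most $2B_2+\bar\delta$. Its endpoints therefore make an angle bounded in terms of $\rho$.

Let $w,w'$ be the endpoints of one of the remaining parts of $\sigma$, of which there are at most two. By (1), the segment $[b(w),b(w')]$ stays at $\dot X$-distance at least $B_2-B_1-\rho-O(\bar\delta)$ from $v_R$. It has no passage along $R$, so $\angle_R(w,w')=O(1)$.
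\end{proof}

Fix a constant $A$, much larger than $B$, $D$ and $\pi\sinh\rho$, and put
\[
\lambda_0=\frac1{100A},\qquad T_0=1000A .
\]
Assume that $T(\cR)\geq T_0$. Let $0<\lambda\leq\lambda_0$, and let $\lambda\bar X$ be the space $\bar X$ with its metric multiplied by $\lambda$. Denote by $\zeta\colon X\to\lambda\bar X$ the natural map, and by $\zeta(R)$ the image of $v_R$.

\begin{defi}
Two elements $p,q$ of $X\cup\cR$ form a \emph{reduced} pair if $\angle_R(p,q)\leq\frac34\ell_R$ for every relation $R\neq p,q$.
\end{defi}

\begin{prop}\label{step}
The following hold.
\begin{enumerate}
\item[(P1)] The map $\zeta$ is equivariant and $\lambda$-Lipschitz, and $\zeta(Y_R)\subset B(\zeta(R),1)$.
\item[(P2)] If $x,y\in X$ form a reduced pair, then $\zeta([x,y])$ lies in the $1$-neighborhood of a segment $[\zeta(x),\zeta(y)]$.
\item[(P3)] Let $(p,q)$ be reduced, and let $R\neq p,q$ satisfy $\angle_R(p,q)\geq A/2$. For every $\alpha$-quasi-convex subset $\Omega$ of $\lambda\bar X$,
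\[
d(\zeta(R),\Omega)\leq\max\{d(\zeta(p),\Omega),\ d(\zeta(q),\Omega),\ \alpha+1\}.
\]
\item[(P4)] If $k\in M\setminus\{1\}$ and $x\in X$, then $(x,kx)$ is not reduced.
\end{enumerate}
\end{prop}

Property (P3) has no additive error. This is what keeps our windmills from drifting.

\begin{proof}
Property (P1) is clear. For the others, identify each relation with its apex. Let $(p,q)$ be reduced, let $\sigma$ be a $(1,\bar\delta)$-quasi-geodesic of $\dot X$ from $p$ to $q$, and let $\bar\sigma$ be its image in $\bar X$. We claim that $\bar\sigma$ is a $(\rho/100)$-local $(1,10\bar\delta)$-quasi-geodesic.

Let $z,z'$ be points of $\sigma$, in this order, at distance at most $\rho/100$ along $\sigma$. It suffices to show that
\begin{equation}\label{local}
d_{\dot X}(z,kz')\geq d_{\dot X}(z,z')-8\bar\delta\qquad\text{for all }k\in M.
\end{equation}
This follows from Theorem \ref{sc}(5), unless $z=(y,t)$ and $z'=(y',t')$ both lie in a ball $B(v_R,\rho/5)$. In that case, by Theorem \ref{sc}(3) and (4), we need only consider $k\in R\setminus\{1\}$. If $\min\{t,t'\}\leq4\bar\delta$, then \eqref{local} follows from $d_{\dot X}(z,kz')\geq|t-t'|$. So assume that $t,t'>4\bar\delta$.

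If $\sigma$ avoids $B(v_R,1)$ between $z$ and $z'$, then $\angle_R(z,z')\leq B$. Otherwise $\sigma$ avoids this ball before $z$ and after $z'$, because a subpath between two visits has length at most $3\bar\delta$. Then $R\neq p,q$, and Lemma \ref{elec}(2) gives $\angle_R(z,z')\leq\frac34\ell_R+2B+O(1)$. In both cases $d_X(y,y')\leq\ell_R-\pi\sinh\rho$. As $k$ moves $y'$ by at least $\ell_R$, we get $d_X(y,ky')\geq\pi\sinh\rho$. Hence $d_{\dot X}(z,kz')=t+t'\geq d_{\dot X}(z,z')$, and the claim is proved.

Property (P2) follows from the claim, stability, and Lemma \ref{elec}(1). For (P4), if $(x,kx)$ were reduced, then $\bar\sigma$ would be a closed $(2,10\bar\delta)$-quasi-geodesic. This would give $d_{\dot X}(x,kx)<\rho/5$, contrary to Theorem \ref{sc}(5).

For (P3) we compute in $\bar X$, before rescaling, and write $\bar p,\bar q,\bar v$ for the images of $p,q,v_R$. By Lemma \ref{elec}(2), the path $\sigma$ meets $B(v_R,1)$. The claim then gives $\gro{\bar p}{\bar q}{\bar v}\leq11\bar\delta$, and shows that $\bar v$ is at distance at least $\rho/3$ from $\bar p$ and from $\bar q$. Choose $y,y'\in\Omega$ realizing the distances from $\bar p$ and $\bar q$ to $\Omega$ up to $\bar\delta$. Then
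\[
\min\{\gro{\bar p}y{\bar v},\ \gro y{y'}{\bar v},\ \gro{y'}{\bar q}{\bar v}\}\leq13\bar\delta .
\]
If the middle term is the minimum, then $d(\bar v,\Omega)\leq\alpha/\lambda+13\bar\delta$. If the first term is, then
\[
d(\bar v,y)\leq d(\bar p,y)-\rho/3+26\bar\delta\leq d(\bar p,\Omega).
\]
The third case is symmetric. Multiplying by $\lambda$ gives (P3).
\end{proof}

Elements of infinite order in $\bar G$ need not have well-placed preimages. The next lemma selects a good one.

\begin{lemm}\label{axis}
Let $\bar g=\bar h^n\in\bar G$ have large translation length in $\lambda\bar X$. Let $h$ be a preimage of $\bar h$ whose translation length is minimal up to $1$, and put $g=h^n$. Then any two points $x,y$ on an axis of $g$ satisfy $\angle_R(x,y)\leq\ell_R/2+O(1)$ for every $R$. Moreover, the image of this axis is at Hausdorff distance $O(1)$ from an axis of $\bar g$.
\end{lemm}

\begin{proof}
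Suppose that the axis runs along $Y_R$ over a length $\theta$. Since $\bar h$ is loxodromic, it does not fix $\zeta(R)$, so $hRh^{-1}\neq R$. The cylinders $Y_R$ and $hY_R$ thus overlap by $O(1)$, which forces $\theta\leq\|h\|+O(1)$.

Let $z$ be the first point of the overlap, in the direction of translation. Then $d(z,hz)=\|h\|+O(1)$ and $\angle_R(z,hz)\geq\theta-O(1)$. By Lemma \ref{angles}(4), some $k\in R$ satisfies $\|kh\|\leq\|h\|-\theta+\ell_R/2+O(1)$. The choice of $h$ gives $\theta\leq\ell_R/2+O(1)$.

Apply (P2) to the pairs $(g^{-m}x,g^mx)$ and let $m$ tend to infinity. This shows that the image of the axis lies close to an axis of $\bar g$. Being connected and $\bar g$-invariant, it passes close to every point of the latter.
\end{proof}

\subsection{Iterated small cancellation}

\begin{defi}\label{sequence}
A \emph{small cancellation sequence} consists of groups $G_i$ acting on length spaces $X_i$, with families of relations $\cR_i$, for $i\geq0$, such that
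\begin{enumerate}
\item $(G_i,X_i,\cR_i)$ satisfies the hypotheses of Theorem \ref{sc}, and $T(\cR_i)\geq T_0$;
\item $G_{i+1}=\bar G_i$ and $X_{i+1}=\lambda_i\bar X_i$, for some $0<\lambda_i\leq\lambda_0$.
\end{enumerate}
It has \emph{exponent} $n$ if every relation is generated by an $n$-th power. Its \emph{kernel} is the kernel of the map from $G_0$ to the direct limit $G_\infty$ of the groups $G_i$.
\end{defi}

Every sequence has exponent $1$. No properness or finiteness is assumed.

\begin{theo}\label{main}
The kernel of a small cancellation sequence of exponent $n$ is free, and has a basis consisting of $n$-th powers of elements of $G_0$.
\end{theo}

The proof occupies the next section. Let $M_i$ be the kernel of $G_i\to G_{i+1}$, and $L_i$ the kernel of $G_i\to G_\infty$.

\begin{lemm}\label{disp}
A non-trivial element of $L_i$ moves every point of $X_i$ by at least $T_0/2$.
\end{lemm}

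\begin{proof}
For some $j\geq i$ its image in $G_j$ belongs to $M_j\setminus\{1\}$. Apply (P4) and Lemma \ref{angles}(1) in $X_j$. The map $X_i\to X_j$ is $1$-Lipschitz.
\end{proof}

\section{Windmills}\label{sec:wind}

Fix a small cancellation sequence of exponent $n$, and base points $o_i\in X_i$ with $o_{i+1}=\zeta(o_i)$. A \emph{pair of level $i$} is a pair $(H,V)$ for the action of $L_i$ on $X_i$. From now on all handles $g_j$ are required to be $n$-th powers in $G_i$. When the level $i$ is understood we drop the index, and we use bars for objects of level $i+1$.

We need one more universal constant, $a\geq\alpha+1$. It is chosen larger than the terms $O(1)$ in Step 2 of the proof of Proposition \ref{lift}, which do not depend on it. All other terms $O(1)$, and hence $D$, may depend on $a$.

\subsection{Saturation}

\begin{defi}
A pair $(H,V)$ of level $i$ is \emph{admissible} if $\angle_R(V)\leq\frac23\ell_R$ for every relation $R\not\subset H$. It is a \emph{windmill} if $\angle_R(V)\leq2A$ for every such $R$.

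Let $\Omega$ be an $\alpha$-quasi-convex subset of $X_{i+1}$. The pair \emph{lies over} $\Omega$ if $\Omega$ is invariant under the image of $H$, and $\Omega^{+a}$ contains $\zeta(V)$ as well as $\zeta(R)$ for every relation $R\subset H$.
\end{defi}

Note that $\angle_R(V)=\infty$ whenever $R\subset H$.

\begin{lemm}\label{location}
Let $(H,V)$ be an admissible pair lying over $\Omega$.
\begin{enumerate}
\item If $\angle_R(V)>A$, then $\zeta(R)\in\Omega^{+a}$.
\item The set $\zeta(\hull V)$ lies in the $O(1)$-neighborhood of $\Omega$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $x,y\in V$. Let $R_1,\dots,R_k$ be the relations $R$ with $\angle_R(x,y)>0.7\,\ell_R$, ordered by their passages along $[x,y]$. They are contained in $H$, by admissibility. Let $u_s$ be the midpoint of the passage along $R_s$. Put $R_0=u_0=x$ and $R_{k+1}=u_{k+1}=y$.

If $R$ differs from $R_s$ and $R_{s+1}$, then $\angle_R(R_s,R_{s+1})=\angle_R(u_s,u_{s+1})+O(1)$. By Lemma \ref{angles}(2), this is $O(1)$ if $R$ is on our list, and at most $0.7\,\ell_R+O(1)$ otherwise. So each pair $(R_s,R_{s+1})$ is reduced. Its two members are sent into $\Omega^{+a}$.

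For (1) we may assume that $R\not\subset H$. Choose $x,y$ with $\angle_R(x,y)>A$. The passage along $R$ overlaps the passages along $R_1,\dots,R_k$ by $O(1)$, so it lies between $u_s$ and $u_{s+1}$ for some $s$. Hence $\angle_R(R_s,R_{s+1})\geq A/2$, and (P3) gives $\zeta(R)\in\Omega^{+a}$.

For (2), the passage along $R_s$ is sent close to $\zeta(R_s)$. The rest of $[x,y]$ consists of subsegments whose endpoints form reduced pairs and are sent close to $\Omega$. We conclude by (P2) and quasi-convexity.
\end{proof}

The next lemma is a variant of the windmill step of \cite{DGO}.

\begin{lemm}[Saturation]\label{saturation}
Let $(H,V)$ be an admissible pair lying over $\Omega$. There is a system of handles, contained in $M$, whose attachment produces a windmill $(H',V')$ lying over $\Omega$.
\end{lemm}

\begin{proof}
Let $\mathcal A$ be the set of relations $R\not\subset H$ with $\angle_R(V)>A$. The group $H$ acts on $\mathcal A$ by conjugation, and this action is free. Indeed, an element of $H$ normalizing $R\in\mathcal A$ preserves the bounded set $\pi_R(V)$. Its translation length is then $O(1)$, so it is trivial by Lemma \ref{disp}. Choose one relation $R_j$ in each orbit, and a generator $r_j$ of $R_j$ that is an $n$-th power.

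Up to $O(1)$, the cylinder $Y_{R_j}$ is a line, which $r_j$ translates by $\ell=\ell_{R_j}$, and $\pi_{R_j}(V)$ spans an interval $I$ of length at most $2\ell/3$. The segment $[o,r_jo]$ passes close to the midpoint of the interval separating $I$ from $r_jI$. Choose $p_j$ there. Then $p_j$ and $q_j=r_j^{-1}p_j$ lie on opposite sides of $I$, at distance at least $\ell/6-O(1)$ from it.

Every other tip is close to the cylinder of another member of $\mathcal A$. By Lemma \ref{angles}(3), it projects close to $I$. Thus all of $U\setminus\{p_j\}$ projects on one side of $p_j$, at distance at least $\ell/6-O(1)\geq2D$. The same holds for $q_j$. So $(r_j,p_j)_j$ is a system of handles. Let $(H',V')$ be the result of attaching it.

If $R$ is $H'$-conjugate to a relation $R'$ with $\angle_{R'}(V)>A$, then $R\subset H'$, and $\zeta(R)\in\Omega^{+a}$ by Lemma \ref{location}. Now let $R$ be any other relation, so that $\angle_R(wV)\leq A$ for all $w\in H'$. We claim that $\angle_R(V')\leq A+O(1)$.

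Let $x,y\in V'$, and let $(t_s)$ be given by Proposition \ref{pingpong}(2). Within distance $D/2$ of $t_s$, for $1\leq s\leq k$, the segment $[x,y]$ runs along the cylinder of an $H'$-conjugate of some $R_j$. This conjugate is not $R$. So the passage along $R$, if its length exceeds $D$, lies between two consecutive points $t_s$ and $t_{s+1}$. These belong to a common translate $wU$. By Lemma \ref{angles}(3),
\[
\angle_R(x,y)\leq\angle_R(wU)+O(1)\leq\angle_R(wV)+O(1)\leq A+O(1).
\]
This proves the claim. In particular $R\not\subset H'$, and $(H',V')$ is a windmill. Since $H'$ and $H$ have the same image and $\zeta(V')=\zeta(V)$, it lies over $\Omega$.
\end{proof}

\subsection{Towers}

\begin{defi}
A \emph{tower of height $m$} is a sequence of pairs $(H_i,V_i)$ of levels $i=0,\dots,m$ such that, for every $i<m$, the group $H_i$ maps onto $H_{i+1}$ and $(H_i,V_i)$ is a windmill lying over $\hull V_{i+1}$. The pair $(H_m,V_m)$ is its \emph{top}.

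A \emph{free extension} of this tower is a tower $(H'_i,V'_i)$ of the same height with $H_i\subset H'_i$ and $V_i\subset V'_i$ for all $i$, such that $H'_0=H_0*F$ for a free group $F$ with a basis of $n$-th powers.

An inclusion of pairs $(H,V)\subset(H',V')$ of level $m$ is \emph{liftable} if every tower with top $(H,V)$ has a free extension with top $(H',V')$.
\end{defi}

We record three observations.
\begin{itemize}
\item An inclusion of the form $(H,V)\subset(H,V')$ is liftable: leave the lower levels unchanged.
\item A composition of liftable inclusions is liftable.
\item Given a sequence of successive liftable inclusions, the inclusion of the first pair in the union is liftable.
\end{itemize}
For the last point, note that an increasing union of towers is a tower, because relations are cyclic groups and the constants $2A$ and $a$ are fixed. At level $0$, the successive free complements combine into a single one.

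\begin{lemm}[Growth]\label{growth}
Assume that attaching handles at level $i$ is always liftable. Let $(H,V)$ be a windmill of level $i$ lying over $\Omega$. There is a liftable inclusion $(H,V)\subset(H',V')$ such that
\begin{enumerate}
\item $(H',V')$ is a windmill lying over $\Omega$, and $H'$ and $H$ have the same image in $G_{i+1}$;
\item $V'$ contains every path that starts at $o$ and is sent by $\zeta$ into $\Omega^{+a}$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $V^+$ be the set of points $y$ with $d(y,V)\leq1$ and $\zeta(y)\in\Omega^{+a}$. The pair $(H,V^+)$ lies over $\Omega$. It is admissible, since $\angle_R(V^+)\leq2A+O(1)$ for $R\not\subset H$. Saturate it, by Lemma \ref{saturation}, to get a new windmill over $\Omega$. Repeat this operation infinitely many times, and let $(H',V')$ be the union. Then $V'$ contains every point of $\zeta^{-1}(\Omega^{+a})$ within distance $1$ of one of its points, which gives (2).
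\end{proof}

\subsection{Lifting handles}

\begin{prop}\label{lift}
At every level, attaching a system of handles is liftable.
\end{prop}

\begin{proof}
At level $0$ this is Proposition \ref{pingpong}(1). Assume it at level $i$, and consider a tower of height $i+1$. Let $(\bar H,\bar V)$ be its top and $(H,V)$ its pair of level $i$. Let $(\bar g_j,\bar p_j)_{j\in J}$ be a system of handles for $(\bar H,\bar V)$, whose attachment produces $(\bar H',\bar V')$.

It suffices to find a liftable inclusion of $(H,V)$ into a windmill that lies over $\hull\bar V'$ and whose group maps onto $\bar H'$.

\medskip\noindent\emph{Step 1. A region that stops short of the tips.}
On the segment $[\bar o,\bar g_j\bar o]$, let $\bar s_j$ and $\bar g_j\bar s'_j$ be the points at distance $D/4$ before and after $\bar p_j$. Let $[\bar o,\bar s_j]$ be the corresponding initial subsegment, and $[\bar o,\bar s'_j]$ the translate by $\bar g_j^{-1}$ of the terminal one. Put
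\[
\Omega=\hull\bar V\ \cup\ \bar H\cdot\bigcup_j\left([\bar o,\bar s_j]\cup[\bar o,\bar s'_j]\right).
\]
This set is $\bar H$-invariant, is contained in $\hull\bar V'$, and is $\alpha$-quasi-convex by Lemma \ref{hull}.

By the definition of handles, every $z\in\Omega$ satisfies $\gro{\bar o}z{\bar p_j}\geq D/4-O(1)$, and the same holds with $\bar q_j$ in place of $\bar p_j$. Translating the second inequality gives $\gro{\bar g_j\bar o}{z'}{\bar p_j}\geq D/4-O(1)$ for every $z'\in\bar g_j\Omega$. Since $\bar p_j$ lies on $[\bar o,\bar g_j\bar o]$, we obtain
\begin{equation}\label{far}
d(\Omega,\bar g_j\Omega)\geq D/2-O(1).
\end{equation}
Apply Lemma \ref{growth} to $\Omega$, and call the resulting windmill $(H,V)$ again. Put $W=\hull V$.

\medskip\noindent\emph{Step 2. Choice of the preimages.}
Write $\bar g_j=\bar h_j^n$, and let $g_j=h_j^n$ be the preimage given by Lemma \ref{axis}. It belongs to $L_i$. The points $\bar s_j$ and $\bar s'_j$ are close to $[\bar q_j,\bar p_j]$, hence to an axis of $\bar g_j$ by Proposition \ref{pingpong}(3). So an axis of $g_j$ contains points $s_j$ and $s'_j$ whose images are close to $\bar s_j$ and $\bar s'_j$.

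Conjugating $h_j$ by an element of $M$, we may assume that $d(o,s_j)\leq d(o,Ms_j)+1$. The pair $(o,s_j)$ is then reduced by Lemma \ref{angles}(4), and $(s_j,s'_j)$ is reduced by Lemma \ref{axis}. By (P2), the path $[o,s_j]\cup[s_j,s'_j]$ is sent into the $O(1)$-neighborhood of $\Omega$. By the choice of $a$ it is sent into $\Omega^{+a}$. Lemma \ref{growth}(2) gives $s_j,s'_j\in V$.

\medskip\noindent\emph{Step 3. The gaps are far apart.}
Let $\gamma_j=[s_j,g_js'_j]$. This segment joins $W$ to $g_jW$. By Lemma \ref{axis},
\begin{equation}\label{half}
\angle_R(\gamma_j)\leq\ell_R/2+O(1)\qquad\text{for every }R.
\end{equation}
By (P2), $\zeta(\gamma_j)$ lies in the ball of radius $D/4+O(1)$ about $\bar p_j$. Call \emph{gaps} the segments $h\gamma_j$ and $hg_j^{-1}\gamma_j$, for $h\in H$ and $j\in J$. We claim that two gaps with different labels are at distance at least $100A$.

Each gap is sent into the ball of radius $D/4+O(1)$ about a tip of level $i+1$. If the two tips are different, then the images of the gaps are at least $D/2-O(1)\geq1$ apart. The claim follows because $\zeta$ is $\lambda_0$-Lipschitz. Otherwise the gaps are $\gamma$ and $k\gamma$, for some $k\in M\setminus\{1\}$. Suppose that $d(z,kz')<100A$ for some $z,z'\in\gamma$. Then \eqref{half} gives
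\[
\angle_R(z',kz')\leq\ell_R/2+100A+O(1)\leq\tfrac34\ell_R
\]
for every $R$. This contradicts (P4), and the claim is proved.

Similarly, \eqref{far} and Lemma \ref{location}(2) give $d(W,g_jW)\geq100A$.

\medskip\noindent\emph{Step 4. The preimages are handles.}
Let $\beta_j$ be a bridge from $W$ to $g_jW$. It is close to a subsegment of $\gamma_j$, and to a subsegment of $[o,g_jo]$. Choose $p_j\in[o,g_jo]$ close to its midpoint. Each of the bridges $h\beta_j$ and $hg_j^{-1}\beta_j$ has one foot in $W$. By Step 3, these feet are pairwise at least $99A$ apart.

Let $t$ be a tip, and $e$ the foot in $W$ of its bridge. By \eqref{foot} and Lemma \ref{broken}, a segment from $t$ to a point of $V$, or to any other tip, passes close to $e$. Hence $\gro u{u'}t\geq d(t,e)-O(1)\geq D$ for all $u,u'\in U\setminus\{t\}$. So $(g_j,p_j)_{j\in J}$ is a system of handles for $(H,V)$. Let $(H',V')$ be the result of attaching it. The group $H'$ maps onto $\bar H'$.

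\medskip\noindent\emph{Step 5. The new pair is admissible.}
Let $R$ be a relation with no $H'$-conjugate contained in $H$. Since $(H,V)$ is a windmill, $\angle_R(wW)\leq2A+O(1)$ for every $w\in H'$.

Let $x,y\in V'$. Following a reduced word, we join $x$ to $y$ by a path that alternates segments with endpoints in translates of $W$ and translates of the bridges. Apart from the first and last ones, the segments of the first kind join two different feet, so they have length at least $99A$. By \eqref{foot} and Lemma \ref{broken}, this path is at Hausdorff distance $O(1)$ from $[x,y]$.

The passage along $R$ follows a segment of the first kind over a length at most $2A+O(1)$. It cannot cover any of the intermediate ones, so it meets at most one bridge. By \eqref{half},
\[
\angle_R(x,y)\leq\ell_R/2+4A+O(1)\leq\tfrac23\ell_R .
\]
In particular $R\not\subset H'$. Thus $(H',V')$ is admissible, and the relations contained in $H'$ are exactly the $H'$-conjugates of those contained in $H$. Since $\hull\bar V'$ is $\bar H'$-invariant and contains $\Omega$, the pair $(H',V')$ lies over $\hull\bar V'$.

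It remains to saturate $(H',V')$ by Lemma \ref{saturation}. We have passed from the original pair to the required windmill by one application of Lemma \ref{growth} and two attachments of handles at level $i$. All three are liftable by the induction hypothesis.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $B_m=B(o_m,1)\subset X_m$. We build, for every $m$, a tower $\mathcal T_m$ of height $m$ with top $(\{1\},B_m)$. The tower $\mathcal T_0$ consists of its top only.

Assume that $\mathcal T_m$ is given. The pair $(\{1\},B_m)$ is a windmill lying over $\hull B_{m+1}$. Placing $(\{1\},B_{m+1})$ on top of $\mathcal T_m$ therefore gives a tower of height $m+1$. Now, for $i=m,m-1,\dots,0$ in this order, apply Lemma \ref{growth} to the current pair of level $i$, with $\Omega=\hull V_{i+1}$. This is allowed by Proposition \ref{lift}. Each application replaces the levels up to $i$ by a free extension, and leaves the higher levels unchanged. Call the resulting tower $\mathcal T_{m+1}$.

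The maps $\zeta$ are $\frac12$-Lipschitz. So Lemma \ref{growth}(2) shows that in $\mathcal T_{m+1}$ the set $V_i$ contains $B(o_i,2^{m+1-i})$.

For each $i$, let $(H_i^\infty,V_i^\infty)$ be the union of the pairs of level $i$ in all these towers. It is a windmill, $H_i^\infty$ maps onto $H_{i+1}^\infty$, and $V_i^\infty=X_i$. Since $\angle_R(X_i)=\infty$, every $R\in\cR_i$ is contained in $H_i^\infty$. Thus $M_i\subset H_i^\infty$ for all $i$.

A descending induction on $i$ now shows that $H_i^\infty$ contains the kernel of $G_i\to G_m$ for every $m>i$. Hence $H_0^\infty=L_0$. On the other hand, $H_0^\infty$ is obtained from the trivial group by successive free products with free groups that have bases of $n$-th powers. The union of these bases is a basis of $L_0$. \qed

\section{Applications}\label{sec:app}

\subsection{Acylindrical actions}

\begin{proof}[Proof of Theorem \ref{intro:acyl}]
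We recall what is proved in \cite[Sections 6.1 and 6.2]{Cou16}. Let $n_1$ be any sufficiently large integer, and let $n\geq n_1$ be an odd multiple of $e(N,X)$. Put $\lambda=c/\sqrt{n_1}$, where $c$ is a universal constant. There are groups $G_i$ acting on $\bar\delta$-hyperbolic length spaces $X'_i$, with $G_0=G$ and $X'_0$ a rescaled copy of $X$, that have the following properties.
\begin{itemize}
\item The group $G_{i+1}$ is the quotient of $G_i$ by a family $\cR_i$ of relations of the form $\langle h^n\rangle$.
\item For the action on $\lambda X'_i$, this family satisfies the hypotheses of Theorem \ref{sc}, and $T(\cR_i)\geq(n/n_1)\,8\pi\sinh\rho$.
\item The space $X'_{i+1}$ is the quotient of the cone-off over $\lambda X'_i$.
\item The kernel $K$ of $G\to\varinjlim G_i$ is contained in $N$ and satisfies assertions (2)--(4).
\end{itemize}
Choose $n_1$ so that $\lambda\leq\lambda_0$, and take $n\geq T_0n_1$. With $X_i=\lambda X'_i$, we obtain a small cancellation sequence of exponent $n$. Theorem \ref{main} gives assertion (1).
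\end{proof}

\subsection{Examples}

\subsubsection*{Hyperbolic groups}

\begin{proof}[Proof of Theorem \ref{intro:tf}]
The statement is clear if $G$ is cyclic. Otherwise, apply Theorem \ref{intro:acyl} to the action of $G$ on its Cayley graph, with $N=G$. The only elliptic element is the identity, so $G/K$ has exponent dividing $n$ and $G^n\subset K$. Since $K$ is generated by $n$-th powers, $K=G^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:hyp}]
In \cite[Section 5]{Cou18}, Coulon runs the same construction with even exponents. For a non-elementary hyperbolic group $G$ he obtains an integer $p$ with the following property. For every large $n_1$ and every multiple $n\geq n_1$ of $p$, there is a sequence with the first three properties listed above whose direct limit is $G/G^n$. As before, it is a small cancellation sequence of exponent $n$ when $n_1$ and $n/n_1$ are large, and Theorem \ref{main} applies.

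For the last assertion, it remains to note that an elementary hyperbolic group has a trivial or infinite cyclic normal subgroup of finite index.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:coro}]
Subgroups of free groups are free, which gives (1). A subgroup with finite image in $G/G^n$ meets $G^n$ in a free subgroup of finite index, which gives (2). For (3), the cover associated with $G^n$ is aspherical and has a free fundamental group.
\end{proof}

\subsubsection*{Mapping class groups}

\begin{proof}[Proof of Theorem \ref{intro:mcg}]
The curve graph of $\Sigma$ is hyperbolic, and the loxodromic elements of $\MCG(\Sigma)$ are exactly the pseudo-Anosov ones \cite{MM}. The action is acylindrical \cite{Bow}. Let $N$ be a torsion-free normal subgroup of finite index $\kappa$, and let $K$ be given by Theorem \ref{intro:acyl}. Assertion (1) of that theorem gives our first claim. Its assertions (2) and (4) give the second. The third follows from its assertion (3), applied to $f^\kappa\in N$.
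\end{proof}

\begin{thebibliography}{CMM21}

\bibitem[Arz06]{Arz} G. N. Arzhantseva, A dichotomy for finitely generated subgroups of word hyperbolic groups, \emph{Contemp. Math.} 394 (2006), 1--10.

\bibitem[Bow08]{Bow} B. H. Bowditch, Tight geodesics in the curve complex, \emph{Invent. Math.} 171 (2008), 281--300.

\bibitem[CMM21]{CMM} M. Clay, J. Mangahas and D. Margalit, Right-angled Artin groups as normal subgroups of mapping class groups, \emph{Compos. Math.} 157 (2021), 1807--1852.

\bibitem[CL63]{CL} D. E. Cohen and R. C. Lyndon, Free bases for normal subgroups of free groups, \emph{Trans. Amer. Math. Soc.} 108 (1963), 526--537.

\bibitem[CDP90]{CDP} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem[Cou14]{Cou14} R. Coulon, On the geometry of Burnside quotients of torsion free hyperbolic groups, \emph{Internat. J. Algebra Comput.} 24 (2014), 251--345. Statement numbers are those quoted in \cite{Cou16}.

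\bibitem[Cou16]{Cou16} R. Coulon, Partial periodic quotients of groups acting on a hyperbolic space, \emph{Ann. Inst. Fourier} 66 (2016), 1773--1857. Section numbers refer to the November 2013 version, arXiv:1311.0855.

\bibitem[Cou18]{Cou18} R. Coulon, Infinite periodic groups of even exponents, arXiv:1810.08372.

\bibitem[DGO17]{DGO} F. Dahmani, V. Guirardel and D. Osin, Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces, \emph{Mem. Amer. Math. Soc.} 245 (2017), no. 1156.

\bibitem[Del96]{Del} T. Delzant, Sous-groupes distingu\'es et quotients des groupes hyperboliques, \emph{Duke Math. J.} 83 (1996), 661--682.

\bibitem[DG08]{DG} T. Delzant and M. Gromov, Courbure m\'esoscopique et th\'eorie de la toute petite simplification, \emph{J. Topol.} 1 (2008), 804--836.

\bibitem[Far98]{Far} B. Farb, Relatively hyperbolic groups, \emph{Geom. Funct. Anal.} 8 (1998), 810--840.

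\bibitem[Gro87]{Gro} M. Gromov, Hyperbolic groups, in \emph{Essays in group theory}, Springer, 1987, 75--263.

\bibitem[Iva06]{Iva} N. V. Ivanov, Fifteen problems about the mapping class groups, \emph{Proc. Sympos. Pure Math.} 74 (2006), 71--80.

\bibitem[IO96]{IO} S. V. Ivanov and A. Yu. Ol'shanskii, Hyperbolic groups and their quotients of bounded exponents, \emph{Trans. Amer. Math. Soc.} 348 (1996), 2091--2138.

\bibitem[KR14]{KR} I. Kapovich and K. Rafi, On hyperbolicity of free splitting and free factor complexes, \emph{Groups Geom. Dyn.} 8 (2014), 391--414.

\bibitem[KW04]{KW} I. Kapovich and R. Weidmann, Freely indecomposable groups acting on hyperbolic spaces, \emph{Internat. J. Algebra Comput.} 14 (2004), 115--171.

\bibitem[MM99]{MM} H. Masur and Y. Minsky, Geometry of the complex of curves I: Hyperbolicity, \emph{Invent. Math.} 138 (1999), 103--149.

\bibitem[NA68]{NA} P. S. Novikov and S. I. Adian, Infinite periodic groups I--III, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 32 (1968).

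\bibitem[Ols91]{Ols} A. Yu. Ol'shanskii, Periodic quotient groups of hyperbolic groups, \emph{Mat. Sb.} 182 (1991), 543--567.

\bibitem[Sun20]{Sun} B. Sun, Cohomology of group theoretic Dehn fillings I: Cohen--Lyndon type theorems, \emph{J. Algebra} 542 (2020), 277--307.

\end{thebibliography}

\end{document}
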